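# Unipotent flows have the shrinking target property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be simple or have property (T), and consider a unipotent flow on $G/\Gamma$. We prove that every sequence of small balls centred in a compact set, and every sequence of spherical sets, is strongly Borel–Cantelli as soon as the sum of the measures diverges. No monotonicity and no lower bound on the spectral gap is assumed. The result for balls also holds for the horocycle flow on moduli spaces of translation surfaces. We obtain the Khintchine dichotomy for cusp excursions of all unipotent flows on all irreducible quotients. We also show that the generic approximation exponent of lattice orbits in the plane is $1/2$, which answers a question of Laurent and Nogueira.

## 1. Introduction

Let $G$ be a connected linear semisimple Lie group without compact factors, $\Gamma$ an irreducible lattice, and $\mu$ the invariant probability measure on $X=G/\Gamma$. Put $D=\dim X$. Let $(u_s)$ be a nontrivial one-parameter unipotent subgroup. For measurable sets $B_n\subset X$ put
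$$Z_N(x)=\#\{1\le n\le N: u_nx\in B_n\},\qquad E_N=\sum_{n\le N}\mu(B_n).$$
If $E_N$ is bounded, almost every orbit hits only finitely many targets. The shrinking target problem asks for a converse. When $E_N\to\infty$, the sequence is called *Borel–Cantelli* if $Z_N\to\infty$ a.e., and *strongly Borel–Cantelli* if $Z_N/E_N\to1$ a.e. We will prove the stronger statement
$$Z_N(x)=E_N+O_x(E_N^{1-\delta})\quad\text{for some }\delta>0\text{ and a.e. }x.\tag{1.1}$$

### Previous results

*Balls.* A map has the *shrinking target property* if every sequence of concentric balls with divergent sum of measures is Borel–Cantelli. Volume-preserving Anosov diffeomorphisms have it (Dolgopyat [Do]). No toral translation has it, and there are analytic mixing maps for which it fails even for nested balls (Fayad [Fa]). For unipotent flows, polynomial mixing handles only balls that shrink much more slowly than the critical rate.

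*Spherical sets.* These are the sets invariant under a fixed maximal compact subgroup $K$. Kelmer [Ke1] and Kelmer–Yu [KY] proved the Borel–Cantelli property for nested spherical sets in rank one groups not locally isomorphic to $\mathrm{SL}_2(\mathbb R)$. In [KY] the strong property is proved when spherical matrix coefficients are summable along the flow. This leaves out the horocycle flow, and flows such as $I+sE_{13}$ on quotients of $\mathrm{SL}_3(\mathbb R)$. For those, [KY] gives a logarithm law.

*Cusps.* Sullivan [Su] and Kleinbock–Margulis [KM] proved the sharp dichotomy for diagonalizable flows. For general unipotent flows the best result is the logarithm law, asked for by Athreya–Margulis [AM] and proved in [KY].

*The plane.* Laurent and Nogueira [LN] showed that the approximation exponents of $\mathrm{SL}_2(\mathbb Z)$-orbits in $\mathbb R^2$ lie in $[1/3,1/2]$ for almost every pair of points, and asked for the generic value. See [MW, Ke2] for bounds for other lattices, and [GGN] for the general problem.

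### New results

Balls are taken with respect to any smooth Riemannian metric on $X$.

**Theorem A.** *Suppose $G$ is simple or has property (T). For every compact $\Omega\subset X$ there is $r_0>0$ such that (1.1) holds for every sequence of balls $B_n=B(y_n,r_n)$ with $y_n\in\Omega$, $r_n\le r_0$ and $\sum r_n^D=\infty$.*

*The same holds for the horocycle flow on the smooth locus $X$ of any affine invariant manifold of unit-area translation surfaces, with its affine measure.*

In particular $u_1$ has the shrinking target property. We know of no earlier smooth zero-entropy system with this property.

**Theorem B.** *Suppose $G$ is simple or has property (T). Then (1.1) holds for every sequence of spherical sets with $E_N\to\infty$.*

For the next theorem, let $\Gamma$ be non-uniform. Let $d$ be the distance on $X$ induced by a right-invariant Riemannian metric on $G$ that is bi-invariant under $K$. By [KM, §5] there is $\varkappa>0$ with $\mu\{x:d(x,x_0)>t\}\asymp e^{-\varkappa t}$ for $t\ge0$.

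**Theorem C.** *For every $G$, every non-uniform irreducible $\Gamma$ and every sequence $t_n\ge0$, the inequality $d(u_nx,x_0)>t_n$ holds infinitely often for almost every $x$ if $\sum e^{-\varkappa t_n}=\infty$, and for almost no $x$ otherwise.*

**Theorem D.** *Let $X$ be as in Theorem A.*

1. *Fix any $y\in X$. Let $\tau_r(x)$ and $\tau_r^c(x)$ be the first positive integer time and the first positive real time at which the orbit of $x$ enters $B(y,r)$. For a.e. $x$, as $r\to0$,*
$$\tau_r(x)=r^{-D+o(1)},\qquad \tau^c_r(x)=r^{-(D-1)+o(1)}.$$
2. *If $X=G/\Gamma$, the following holds for almost every $y$, and for every $y$ if $X$ is compact. For any positive nonincreasing $r(s)$, the set $\{s>0:u_sx\in B(y,r(s))\}$ is unbounded for almost every $x$ if $\int^\infty r(s)^{D-1}ds=\infty$, and for almost no $x$ otherwise.*

**Theorem E.** *Let $\Gamma$ be any lattice in $\mathrm{SL}_2(\mathbb R)$. For every nonzero $\mathbf y\in\mathbb R^2$ and almost every $\mathbf x\in\mathbb R^2$,*
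$$\min_{\gamma\in\Gamma,\ \|\gamma\|\le T}|\gamma\mathbf x-\mathbf y|=T^{-1/2+o(1)}.$$
*Moreover, the following holds for almost every $\mathbf y$, and for every $\mathbf y\neq0$ if $\Gamma$ is cocompact. For positive nonincreasing $\psi$, the inequality $|\gamma\mathbf x-\mathbf y|<\psi(\|\gamma\|)$ has infinitely many solutions $\gamma\in\Gamma$ for almost every $\mathbf x$ if $\sum\psi(n)^2=\infty$, and for almost no $\mathbf x$ otherwise.*

We do not prove Theorems A, B and D for non-simple groups without property (T). Theorem C does cover these groups.

### Method

We work with a copy of $\mathrm{SL}_2(\mathbb R)$ containing the flow. There are two main ideas.

For spherical sets the variance of $Z_N$ can be too large. We subtract from each target a few geodesic translates of it, with small coefficients. This costs little in $L^1$ and makes the targets almost orthogonal along the flow (§3). The correction is suggested by the fact that horocycle-invariant distributions are generalized eigenvectors of the geodesic flow (Flaminio–Forni [FF]).

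For balls we prove mixing at a scale that does not depend on the spectral gap (§4). Finiteness of the small spectrum implies a bound of Sarnak–Xue type [SX]. Margulis's thickening argument turns this into a sharp variance bound for horocycle averages. A commutation identity then converts the variance bound into a bound for individual correlations.

## 2. Preliminaries

Let $S=\mathrm{SL}_2(\mathbb R)$ and $K_S=\mathrm{SO}(2)$, and let $\|g\|$ be the operator norm. Put
$$u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad v_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\quad d_T=\begin{pmatrix}T&0\\0&T^{-1}\end{pmatrix},\quad w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Direct multiplication gives
$$d_Tu_sd_T^{-1}=u_{T^2s},\quad d_Tv_sd_T^{-1}=v_{s/T^2},\quad wu_sw^{-1}=v_{-s},\quad u_s=v_{1/s}\,d_s\,w\,v_{1/s},\tag{2.1}$$
$$u_\xi\, d_T\,v_\zeta=v_{\zeta/(TT')}\,d_{T'}\,u_{\xi/(TT')},\qquad T'=T+\xi\zeta/T.\tag{2.2}$$
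When $S$ acts on $(X,\mu)$ we write $(gf)(x)=f(g^{-1}x)$, so that $g1_B=1_{gB}$. The letter $C$ denotes constants that may change from line to line. Implied constants may depend on $\epsilon$.

Let $\mathcal H$ be a unitary representation of $S$. On $\mathcal H^{K_S}$ the Casimir operator has spectrum $z(1-z)$, with $z\in[0,\frac12)\cup(\frac12+i[0,\infty))$. If $\mathsf P$ is its spectral resolution, then
$$\langle gf,f'\rangle=\int\varphi_z(\|g\|)\,d\langle \mathsf P_zf,f'\rangle\qquad(f,f'\in\mathcal H^{K_S}),\tag{2.3}$$
where $\varphi_z$ is the spherical function. It is positive for real $z$, and
$$\varphi_\sigma(T)\asymp_\sigma T^{-2\sigma}\quad(0\le\sigma<\tfrac12),\qquad |\varphi_z|\le\varphi_\sigma\quad(0\le\sigma\le\operatorname{Re}z\le\tfrac12).\tag{2.4}$$

We call $\mathcal E(\mathcal H)=\mathsf P([0,\frac12))\mathcal H^{K_S}$ the *exceptional space*. A probability-preserving action is *essentially tempered* if, on $L^2(X)^{K_S}$, the projection $\mathsf P([0,\sigma])$ has finite rank for every $\sigma<\frac12$.

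Put
$$c(z)=\frac{\Gamma(\frac12-z)}{\sqrt\pi\,\Gamma(1-z)},\qquad M_z(T)=c(z)T^{-2z}+c(1-z)T^{2z-2}.$$
For real $\tau$ we have $c(\frac12+i\tau)=\frac{i}{\pi\tau}+O(1)$ when $0<|\tau|\le1$, and $|c(\frac12+i\tau)|\ll|\tau|^{-1/2}$ when $|\tau|\ge1$.

**Lemma 2.1.** *Uniformly for $0\le\operatorname{Re}z\le1$ and $T\ge2$, we have $\varphi_z(T)=M_z(T)+O(T^{-4})$.*

*Proof.* The classical connection formula for Legendre functions reads
$$\varphi_z(T)=c(z)T^{-2z}\,{}_2F_1(\tfrac12,z;z+\tfrac12;T^{-4})+(z\leftrightarrow1-z).$$
The Taylor coefficients of both hypergeometric series have modulus at most $1$. Also $c$ is bounded on the strip outside the disc $|z-\frac12|<\frac14$. This proves the claim outside the disc. Inside it, $\varphi_z-M_z$ is holomorphic because the two poles cancel, and the maximum principle applies. ∎

**Lemma 2.2.** *If $E_N\to\infty$ and $\|Z_N-E_N\|_1\ll E_N^{1-\delta}$ for some $\delta\in(0,1)$ and all large $N$, then (1.1) holds.*

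*Proof.* Let $N_k$ be the first $N$ with $E_N\ge k^{4/\delta}$. By Markov's inequality, $|Z_{N_k}-E_{N_k}|>E_{N_k}^{1-\delta/2}$ on a set of measure $O(k^{-2})$. So for a.e. $x$ this happens for finitely many $k$. Since $Z_N$ is monotone and $E_{N_{k+1}}-E_{N_k}\ll E_{N_k}^{1-\delta/4}$, we get (1.1) with exponent $\delta/4$. ∎

## 3. Rotation-invariant targets

**Theorem 3.1.** *Let $S$ act ergodically on a probability space, preserving the measure, and fix $a>0$. Let $B_n$ be $K_S$-invariant sets with $E_N\to\infty$. Suppose that the spectral measures of all the $1_{B_n}$, restricted to $[0,\frac12)$, are supported on one finite set. Then (1.1) holds for $Z_N(x)=\#\{n\le N:u_{an}x\in B_n\}$.*

*Proof.* Put $f_n=1_{B_n}-\mu(B_n)$, so that $Z_N-E_N=\sum_{n\le N}u_{-an}f_n$. By ergodicity the $f_n$ have no spectral mass at $0$. Their spectrum in $[0,\frac12)$ therefore lies in a set $\{z_1,\dots,z_J\}\subset(0,\frac12)$. Put $z_0=\frac12$ and $z_*=\min_{j\ge0} z_j$. For $R\ge2$ define
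$$q(t)=\prod_{j=0}^J(1-R^{-2z_j}t)=\sum_{j=0}^{J+1}q_jt^j,\qquad Qf=\sum_j q_j\,d_R^{\,j}f.$$
Then $q_0=1$, and the other coefficients are $O(R^{-2z_*})$. We claim that, with constants independent of $R$ and $N$,
$$\Big\|\sum_{n\le N}u_{-an}Qf_n\Big\|_2^2\ll R^CE_N.\tag{3.1}$$
Since $\|Qf_n-f_n\|_1\ll R^{-2z_*}\mu(B_n)$, the claim gives
$$\|Z_N-E_N\|_1\ll R^{-2z_*}E_N+R^{C/2}E_N^{1/2}.$$
Taking $R$ to be a small power of $E_N$ and applying Lemma 2.2 proves the theorem.

We now prove (3.1). By (2.3), its left side equals
$$\int\sum_{n,n'\le N}k_z(n'-n)\,d\langle\mathsf P_zf_n,f_{n'}\rangle,\qquad k_z(l)=\sum_{j,j'}q_jq_{j'}\,\varphi_z\big(\|d_R^{-j'}u_{al}d_R^{\,j}\|\big).$$
The matrix of measures $d\langle\mathsf P_zf_n,f_{n'}\rangle$ is positive semidefinite, with total trace at most $E_N$. So it suffices to bound the norm of the Toeplitz matrix $(k_z(n'-n))$ by $O(R^C)$. For this it is enough to show
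$$\Big|\sum_{|l|<N}k_z(l)e^{il\theta}\Big|\ll R^C\tag{3.2}$$
uniformly for $|\theta|\le\pi$ and $z\in\{z_1,\dots,z_J\}\cup(\frac12+i(0,\infty))$. The point $z=\frac12$ follows by continuity.

*Step 1: the kernel.* Let $T=\|d_R^{-j'}u_{al}d_R^{\,j}\|$ and $T_0=a|l|R^{-j-j'}$. Then
$$T^2+T^{-2}=T_0^2+R^{2(j-j')}+R^{2(j'-j)}.$$
For $|l|$ larger than a suitable power of $R$, this gives $T\ge T_0\ge2$ and $\log(T/T_0)\ll R^Cl^{-2}$. In that range
$$M_z(T)-M_z(T_0)\ll R^Cl^{-2}.$$
Indeed, if $z\in\{z_1,\dots,z_J\}$, or $z=\frac12+i\tau$ with $\tau\le1$, then $TM_z'(T)$ is bounded for $T\ge2$. If $\tau\ge1$, the difference is
$$\ll T_0^{-1}\tau^{-1/2}\min\{1,\tau\log(T/T_0)\}\le T_0^{-1}\big(\log(T/T_0)\big)^{1/2}.$$
By Lemma 2.1 we obtain
$$k_z(l)=c(z)\,q(R^{2z})^2\,|al|^{-2z}+c(1-z)\,q(R^{2-2z})^2\,|al|^{2z-2}+O(R^Cl^{-2}).\tag{3.3}$$

The factor $j=0$ of $q$ gives $|q(R^{1\pm2i\tau})|\ll R^C\min(1,\tau)$. Hence for $z=\frac12+i\tau$ both coefficients in (3.3) are
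$$O\big(R^C\min(\tau,\tau^{-1/2})\big).\tag{3.4}$$
For $z\in\{z_1,\dots,z_J\}$ they are $O(R^C)$. Since $k_z(l)\ll1$, formula (3.3) extends to all $l\ne0$ after increasing $C$.

*Step 2: summation.* For $z\in\{z_1,\dots,z_J\}$, the first term of (3.3) vanishes and the second is summable in $l$. This proves (3.2) for these $z$.

For $z=\frac12+i\tau$, (3.2) follows from (3.4) and the estimate
$$\sum_{1\le l<N}l^{-1\pm2i\tau}e^{il\theta}\ll\tau^{-1}+\log(2+\tau).$$
To prove this estimate, split the sum into ranges.

- The ranges $l\le1+\tau$ and $1/|\theta|<l\le(1+\tau)/|\theta|$ contribute $O(\log(2+\tau))$ trivially.
- For $1+\tau<l\le1/|\theta|$, replacing $e^{il\theta}$ by $1$ and then the sum by an integral costs $O(1)$. The integral is $O(1/\tau)$.
- For $l>(1+\tau)/|\theta|$, the sequence $l^{-1\pm2i\tau}$ has size and total variation $O(|\theta|)$. Partial summation gives $O(1)$. ∎

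## 4. Mixing of small balls

In §§4–5, $X$ is a Riemannian manifold of dimension $D$, and $\mu$ is a probability measure with smooth positive density. We assume that $S$ acts smoothly, locally freely and ergodically, preserving $\mu$, and that the action is essentially tempered. Note that $D\ge3$.

Fix a compact set $\Omega\subset X$. A *ball of radius $r$* will mean a set $B=kB(y,r)$ with $k\in K_S$, $y\in\Omega$ and $0<r\le r_0$. We take $r_0$ small, and decrease it finitely many times so that radii may be multiplied by fixed constants. We write $B^{\pm\rho}$ and $2B$ for the concentric balls of radii $r\pm\rho$ and $2r$. Throughout, $B$ and $B'$ have radii $r,r'$ and measures $m,m'$.

**Theorem 4.1.** *There is $\delta>0$ such that for all balls $B,B'$ and all $g\in S$,*
$$|\mu(gB\cap B')-mm'|\ll\|g\|^{-\delta}\Big(mm'+\frac{m+m'}{\|g\|}\Big).$$

### 4.1. Elementary facts

Smoothness and local freeness give the following.

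- **(B1)** $m\asymp r^D$, and $\mu(B^{\pm\rho})=(1+O(\rho/r))m$ for $\rho\ll r$.
- **(B2)** If $\|g-1\|\le\rho\ll r$, then $B^{-C\rho}\subset gB\subset B^{+C\rho}$.
- **(B3)** Let $O$ be a fixed bounded subset of a $j$-dimensional closed subgroup of $S$. Then $\{h\in O:hx\in B\}$ has Haar measure $O(r^j)$, uniformly in $x\in X$.

For (B3), observe that if $hx,h'x\in B$ and $h'h^{-1}$ lies in a small fixed neighbourhood of $1$, then $h'h^{-1}=1+O(r)$.

Define
$$A_Lf=\frac1L\int_0^Lu_sf\,ds,\qquad \omega_B(L)=\sup_{x\in X}\frac1L\,\operatorname{area}\{(s,b):|s|\le L,\ |b|\le1,\ d_{e^b}u_sx\in B\}.$$
Subdividing the range of $s$ and using (B3) gives
$$\omega_B(L')\ll\omega_B(L)\ll r^2\qquad(1\le L\le L').\tag{4.1}$$
We also have
$$\|A_L1_B\|_2^2=\int_0^L\frac{2(L-s)}{L^2}\,\mu(u_sB\cap B)\,ds.\tag{4.2}$$

### 4.2. Spectral input

An ergodic, essentially tempered action has a spectral gap. Let $\partial$ be the generator of $K_S$ and put $\mathcal S(F)=\sum_{j=0}^3\|\partial^jF\|_2$. By Ratner [Ra] there is $\beta>0$ such that, for real $F,F'$,
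$$\Big|\langle gF,F'\rangle-\int F\int F'\Big|\ll\|g\|^{-\beta}\mathcal S(F)\mathcal S(F').\tag{4.3}$$
The exponent $\beta$ may be arbitrarily small. The exponent in the next lemma does not depend on it.

**Lemma 4.2.** *For $K_S$-invariant $F,F'\in L^2(X)$ and $T\ge1$,*
$$|\langle d_TF,F'\rangle|\ll\big(\|F\|_1+T^{-1/2+\epsilon}\|F\|_2\big)\big(\|F'\|_1+T^{-1/2+\epsilon}\|F'\|_2\big).$$

*Proof.* Let $\Phi_j$ be an orthonormal eigenbasis of the finite-dimensional range of $\mathsf P([0,\frac12-\epsilon])$, with parameters $z_j$. By (2.3) and (2.4),
$$|\langle d_TF,F'\rangle|\ll\sum_jT^{-2z_j}|\langle F,\Phi_j\rangle\langle F',\Phi_j\rangle|+T^{-1+2\epsilon}\|F\|_2\|F'\|_2.$$
Bounded functions are dense, so there are bounded $K_S$-invariant $h_j$ with $\langle h_j,\Phi_i\rangle=\delta_{ij}$. Then
$$\int_{K_S}k\,d_{\sqrt T}\,h_j\,dk=\varphi_{z_j}(\sqrt T)\,\Phi_j+O_{L^2}(T^{-1/2+\epsilon}).$$
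The left side is bounded pointwise by $\|h_j\|_\infty$. Pairing with $F$ gives
$$T^{-z_j}|\langle F,\Phi_j\rangle|\ll\|F\|_1+T^{-1/2+\epsilon}\|F\|_2.$$
The same holds for $F'$, and the lemma follows. ∎

### 4.3. Thickening

**Lemma 4.3.** *There is $\eta_0>0$ with the following property. Suppose*
$$0<\eta\le\eta_0,\quad L\ge1/r,\quad L'\ge1/r',\quad T\ge\max\Big\{\sqrt{LL'},\ \frac1{\eta r},\ \frac1{\eta r'}\Big\},$$
*and put $M=T/\sqrt{LL'}$. Then there are functions $F,F'\ge0$ with*
$$\frac1{\eta T}\int_T^{(1+\eta)T}\mu(u_sB\cap B')\,ds\le(1+O(\eta))\langle d_MF,F'\rangle.$$
*They satisfy $\int F=(1+O(\eta))m$ and, for $0\le j\le3$,*
$$\|\partial^jF\|_1\ll\eta^{-C}m,\qquad \|\partial^jF\|_2\ll\eta^{-C}\min\big\{\|A_L1_{2B}\|_2,\ (m\,\omega_{2B}(L))^{1/2}\big\},$$
*and likewise for $F'$ with $B',m',L'$.*

*Proof.* Let $g=v_\zeta d_{e^b}u_\xi$ and $g'=v_{\zeta'}d_{e^{b'}}u_{\xi'}$ be random elements of $S$ whose six coordinates are independent. We choose smooth densities, of $C^3$ norm $O(\eta^{-C})$, such that:

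- $\xi,\zeta,\xi',\zeta',b'$ lie in $[-\eta^2,\eta^2]$;
- $b$ lies in $[-2\eta,2\eta]$ and has density at least $(1-O(\eta))/\eta$ on $[-2\eta^2,\eta+2\eta^2]$.

Put $R=\sqrt L$ and $R'=\sqrt{L'}$. Let $B_+$ and $B'_+$ be obtained by multiplying the radii by $1+C\eta$, with $C$ large. Define
$$F=\mathbb E\,[g\,d_R\,w\,1_{B_+}],\qquad F'=\mathbb E\,[g'^{-1}d_{R'}^{-1}1_{B'_+}].$$
Then
$$\langle d_MF,F'\rangle=\mathbb E\,\mu(d_{R'}g'd_Mg\,d_Rw\,B_+\cap B'_+).$$
By (2.2), $g'd_Mg=v_{O(\eta^2)}\,d_{Me^{b+\theta}}\,u_{O(\eta^2)}$, where $\theta=b'+\log(1+\xi'\zeta/M^2)$ is independent of $b$ and $|\theta|\le2\eta^2$. Put $s=Te^{b+\theta}$. By (2.1) and the hypotheses on $L,L',T$,
$$d_{R'}g'd_Mg\,d_Rw=v_{O(\eta r')}\,d_sw\,v_{O(\eta r)}=v_{O(\eta r')}\,u_s\,v_{O(\eta r)}.$$
So (B2) gives $\langle d_MF,F'\rangle\ge\mathbb E\,\mu(u_sB\cap B')$. The variable $b+\theta$ has density at least $(1-O(\eta))/\eta$ on $[0,\eta]$, which proves the main inequality. The value of $\int F$ comes from (B1).

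For the norms, note that
$$g\,d_Rw=d_Rw\;u_{-L\zeta}\,d_{e^{-b}}\,v_{-\xi/L},\qquad g'^{-1}d_{R'}^{-1}=d_{R'}^{-1}\;u_{-L'\xi'}\,d_{e^{-b'}}\,v_{-\zeta'/L'},$$
and that $v_{-\xi/L}B_+\subset2B$ if $\eta_0$ is small. Derivatives of $F$ fall on the density of $g$. Hence $|\partial^jF|\ll\eta^{-C}\,d_Rw\,\Theta$ pointwise, where
$$\Theta=\frac1L\int_{-L}^L\int_{-1}^1u_s\,d_{e^b}1_{2B}\,db\,ds.$$
We have $\|\Theta\|_1\ll m$ and $\|\Theta\|_\infty\le\omega_{2B}(L)$. Since $u_sd_{e^b}=d_{e^b}u_{se^{-2b}}$, Minkowski's inequality also gives $\|\Theta\|_2\ll\|A_L1_{2B}\|_2$. The same argument applies to $F'$. ∎

### 4.4. The variance of horocycle averages

**Proposition 4.4.** *There is $\gamma>0$ such that the following hold for every $\epsilon>0$.*

**(a)** *If $1\le T\le1/(\eta_0r)$, then*
$$\int_T^{2T}\mu(u_sB\cap B)\,ds\ll r^{-1}m\,\omega_{2B}(T).$$

**(b)** *If $T\ge1/(\eta_0\min(r,r'))$ and $M=T\sqrt{rr'}$, then*
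$$\frac1T\int_T^{2T}\mu(u_sB\cap B')\,ds\ll\Big(m^2+\frac{m\,\omega_{2B}(1/r)}{M^{1-\epsilon}}\Big)^{1/2}\Big(m'^2+\frac{m'\,\omega_{2B'}(1/r')}{M^{1-\epsilon}}\Big)^{1/2}.$$

**(c)** *For all $L>0$,*
$$\|A_L1_B\|_2^2\le\frac2L\int_0^L\mu(u_sB\cap B)\,ds\ll m^2+\frac{rm(1+L)^\epsilon}{L}.$$

**(d)** *If $L=\Lambda r/m$ with $\Lambda\ge1$, then $\|A_L1_B-m\|_2^2\ll r^{-\epsilon}\Lambda^{-\gamma}m^2$.*

*Proof.* (a) Let $s\in[T,2T]$ and $|\theta|\le cr$, where $c$ is a small constant. Then $|\theta s|\le\frac12$, and
$$v_\theta u_s=d_{e^b}\,u_{s'}\,v_{\theta e^b},\qquad e^{-b}=1+\theta s,\quad s'=se^{-b}.$$
By (B2), $\mu(u_sB\cap B)\le\mu(d_{e^b}u_{s'}(2B)\cap2B)$. Average over $\theta$. The map $(s,\theta)\mapsto(s',b)$ is injective, with Jacobian $\asymp T$. So the integral in (a) is
$$\ll\frac1{rT}\int_{|s'|\le4T}\int_{|b|\le1}\mu(d_{e^b}u_{s'}(2B)\cap2B)\,db\,ds'\ll\frac mr\,\omega_{2B}(T).$$

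(b) Cover $[T,2T]$ by $O(1)$ intervals and apply Lemma 4.3 with $\eta=\eta_0$, $L=1/r$ and $L'=1/r'$. The Sobolev inequality on the circle gives
$$F(x)\ll\int_{K_S}(F+|\partial F|)(kx)\,dk.$$
The right side is $K_S$-invariant. It has $L^1$ norm $O(m)$ and $L^2$ norm $O((m\,\omega_{2B}(1/r))^{1/2})$. Majorize $F'$ in the same way and apply Lemma 4.2.

(c) The first inequality follows from (4.2). By (B3), the range $s\le1$ contributes $O(rm)$ to the integral. By (a), (b) and (4.1), each dyadic range $[T,2T]$ with $T\ge1$ contributes $O(Tm^2+rmT^\epsilon)$. Sum over the ranges.

(d) Put $L_1=r/m\asymp r^{1-D}$. Since $D\ge3$ and $r_0$ is small, $L_1\ge1/(\eta_0r)$. By (c), the range $s\le\Lambda^{1/2}L_1$ contributes $O(r^{-\epsilon}\Lambda^{-1/2}m^2)$ to (4.2).

Let $\eta=\eta_0\Lambda^{-\gamma}$ with $\gamma\le\frac12$. Cover $[\Lambda^{1/2}L_1,L]$ by consecutive intervals $[T,(1+\eta)T]$. Apply Lemma 4.3 to each of them, with $B'=B$ and both length parameters equal to $L_1$. Then $M\ge\Lambda^{1/2}$, and (c) gives $\|A_{L_1}1_{2B}\|_2^2\ll r^{-\epsilon}m^2$. By (4.3), the mean of $\mu(u_sB\cap B)$ over each interval is at most
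$$m^2\big(1+O(\eta+\eta^{-2C}r^{-\epsilon}\Lambda^{-\beta/2})\big)=m^2\big(1+O(r^{-\epsilon}\Lambda^{-\gamma})\big),$$
provided $\gamma\le\beta/(4C+2)$.

The weight in (4.2) has integral $1$ and varies by $O(\eta/L)$ on each interval. Hence $\|A_L1_B\|_2^2\le m^2(1+O(r^{-\epsilon}\Lambda^{-\gamma}))$. Finally, $\|A_L1_B-m\|_2^2=\|A_L1_B\|_2^2-m^2$. ∎

### 4.5. Proof of Theorem 4.1

The class of balls is $K_S$-invariant, so we may assume $g=d_T$ with $T\geq1$. We may also assume that $T$ is large.

Let $\bar A_L$ be the analogue of $A_L$ for $v_s$. Conjugating by $w$ shows that the norm bounds in (c) and (d) also hold for $\bar A_L$. Put
$$I(B,B')=\frac1{L^2}\int_0^L\!\!\int_0^L\mu(u_\xi d_Tv_\zeta B\cap B')\,d\xi\,d\zeta=\langle d_T\bar A_L1_B,\ A_L^*1_{B'}\rangle.$$
By Cauchy–Schwarz,
$$|I(B,B')-mm'|\le\|\bar A_L1_B-m\|_2\,\|A_L1_{B'}-m'\|_2.\tag{4.4}$$
Let $\rho=\max(L,L^2)/T^2$, and suppose $\rho\le\min(r,r')$. By (2.2), $u_\xi d_Tv_\zeta=g_1d_Tg_2$ with $g_i=1+O(\rho)$. So (B2) gives
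$$I(B^{-C\rho},B'^{-C\rho})\le\mu(d_TB\cap B')\le I(B^{+C\rho},B'^{+C\rho}).\tag{4.5}$$
Put $\delta_0=1/(8D)$ and $r_*=T^{-(1+\delta_0)/D}$. Note that $r_*^{1/2}\le T^{-4\delta_0}$.

*Case 1: $r,r'\ge r_*$.* Take $L=T^{1-\delta_0/2}r_*^{1/2}\ge1$, so that $\rho=T^{-\delta_0}r_*$. For each of the four balls in (4.5), the parameter $\Lambda$ in (d) satisfies
$$\Lambda\gg Lr_*^{D-1}=T^{-3\delta_0/2}r_*^{-1/2}\ge T^{\delta_0}.$$
Also $1/r,1/r'\le T$. So (d), (4.4), (4.5) and (B1) give
$$\mu(d_TB\cap B')=mm'(1+O(T^{-\delta}))$$
for some fixed $\delta\in(0,\delta_0]$.

In the two remaining cases $mm'\ll(m+m')T^{-1-\delta_0}$. It therefore suffices to prove the same bound for $\mu(d_TB\cap B')$.

*Case 2: exactly one radius is less than $r_*$.* Increase that radius to $r_*$ and apply Case 1.

*Case 3: $r,r'<r_*$.* Increasing the smaller radius, assume $r=r'$. Take $L=\min(rT^2,r^{1/2}T)$, so that $\rho=r$ and $L\le T$. By (c), (4.4) and (4.5),
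$$\mu(d_TB\cap B')\ll m^2+\frac{rmT^\epsilon}{L}\ll m^2+mT^\epsilon\big(T^{-2}+r^{1/2}T^{-1}\big)\ll mT^{-1-\delta_0}.\qquad∎$$

**Corollary 4.5.** *For every sequence of balls, $\|Z_N-E_N\|_2^2\ll E_N^{2-\delta}$ whenever $E_N\ge1$. Hence (1.1) holds if $E_N\to\infty$.*

*Proof.* Write $m_n=\mu(B_n)$. Since $\|u_l\|\asymp1+|l|$, Theorem 4.1 bounds the variance by a constant times
$$E_N+\sum_{k,n\le N}m_km_n(1+|k-n|)^{-\delta}.$$
For fixed $k$, use $m_n\le1$ when $|k-n|\le E_N$, and bound the kernel by $E_N^{-\delta}$ otherwise. This gives $\sum_nm_n(1+|k-n|)^{-\delta}\ll E_N^{1-\delta}$. Now apply Lemma 2.2. ∎

## 5. Hitting times and continuous time

Fix $y\in X$ and let $B=B(y,r)$. Sampling the orbit at times $r$ apart and using (B2) gives
$$\mu\{x:u_sx\in B\text{ for some }|s|\le L\}\ll Lr^{D-1}\qquad(L\ge1).\tag{5.1}$$

**Proposition 5.1.** *Statement 1 of Theorem D holds in the setting of §4.*

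*Proof.* Fix a small $\sigma>0$. The events $\tau_r<r^{-D+\sigma}$ and $\tau^c_r<r^{1-D+\sigma}$ have measure $O(r^\sigma)$, by the union bound and (5.1).

The events $\tau_r>r^{-D-\sigma}$ and $\tau_r^c>r^{1-D-\sigma}$ have measure $O(r^{\sigma'})$ for some $\sigma'>0$. This follows from Chebyshev's inequality, with Corollary 4.5 for a constant sequence and with Proposition 4.4(d) respectively.

Apply the Borel–Cantelli lemma along $r=2^{-k}$, and use monotonicity in $r$. ∎

Call $y$ *Diophantine* if there is $\kappa\in(0,1)$ such that, for all small $r$,
$$\omega_{B(y,r)}(L)\ll r^2L^{-\kappa}\qquad(1\le L\le r^{-2}).\tag{5.2}$$

**Proposition 5.2.** *The dichotomy in statement 2 of Theorem D holds for every Diophantine $y$.*

*Proof.* The convergence case follows from (5.1), applied to dyadic ranges of $s$.

Suppose the integral diverges. Put
$$r_k=\min\{r(2\cdot4^k),\,4^{-k/(D-1)}\},\qquad a_k=4^kr_k^{D-1}\le1.$$
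Then $r_k$ is nonincreasing and $\sum a_k=\infty$. Keep only the large $k$ with $a_k\ge k^{-2}$. The sum still diverges. Put $B_k=B(y,r_k)$, $m_k=\mu(B_k)$, and
$$Y_k(x)=r_k^{-1}\int_{4^k}^{2\cdot4^k}1_{B_k}(u_sx)\,ds,\qquad\text{so that }\int Y_k\asymp a_k.$$

*Diagonal terms.* Consider $\int_0^{4^k}\mu(u_sB_k\cap B_k)\,ds$. The range $s\le1$ contributes $O(r_km_k)$. By (5.2) and Proposition 4.4, a dyadic range $[T,2T]$ contributes

- $O(r_km_kT^{-\kappa})$ if $1\le T\le1/(\eta_0r_k)$;
- $O(Tm_k^2+T^\epsilon r_k^{1+\kappa}m_k)$ if $T>1/(\eta_0r_k)$.

Since $4^k\le r_k^{1-D}$, the total is $O(r_km_k)$ for small $\epsilon$. Hence $\int Y_k^2\ll a_k$.

*Off-diagonal terms.* For $k<l$,
$$\int Y_kY_l\le\frac{4^k}{r_kr_l}\int_{4^l/2}^{2\cdot4^l}\mu(u_sB_k\cap B_l)\,ds.$$
We have $4^lr_l\ge l^{-2}r_l^{2-D}$, and $r_l$ decays exponentially in $l$. So Proposition 4.4(b) applies, with $M\gg4^lr_l$. For small $\epsilon$,
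$$M^{1-\epsilon}\gg r_l^{2+\kappa-D}\ge r_k^{2+\kappa-D}.$$
By (5.2), the two factors in (b) are then $O(m_k)$ and $O(m_l)$. Hence $\int Y_kY_l\ll a_ka_l$.

By Cauchy–Schwarz, the set where $\sum_{k\ge k_0}Y_k>0$ has measure bounded below, independently of $k_0$. So the set $W$ of points with an unbounded set of hitting times has positive measure. Since $r(s)$ is nonincreasing, $u_tW\subset W$ for $t\ge0$. The flow is mixing by (4.3), so $\mu(W)=1$. ∎

## 6. Proofs of the main theorems

### 6.1. The exceptional space of $G/\Gamma$

By the Jacobson–Morozov theorem, $(u_s)$ extends to a homomorphism $S\to G$. The resulting action on $G/\Gamma$ is locally free, and it is ergodic by Moore's theorem.

In this subsection we choose a Cartan involution of $G$ extending the standard one of $S$. Then $K_S$ maps into $K$, and $d_T=\exp((\log T)H)$ with $H$ in a closed Weyl chamber $\mathfrak a^+$. All restricted roots take integer values on $H$. If $(u_s)$ has a nontrivial component in a simple factor with highest restricted root $\lambda$, then $\lambda(H)\ge2$.

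We use two known results about a nontrivial irreducible unitary representation $\pi$ of a connected linear simple group $G_1$. In both, the $K$-finite matrix coefficients are evaluated at $\exp Y$ with $Y\in\mathfrak a^+$.

**(R1)** (Oh [Oh, Theorem 1.1].) Suppose $G_1$ has real rank at least two. Let $\mathcal O$ be a set of pairwise strongly orthogonal, non-multipliable positive roots. Then the coefficients are
$$O\Big(\exp\big(-(\tfrac12-\epsilon)\textstyle\sum_{\alpha\in\mathcal O}\alpha(Y)\big)\Big).$$
For $K$-invariant unit vectors the constant is independent of $\pi$.

**(R2)** Suppose $G_1$ has real rank one. Unless $\pi$ is a spherical complementary series, the coefficients are $O(e^{-(1/2-\epsilon)\lambda(Y)})$. If $G_1$ has property (T) and $\pi$ is spherical, they are $O(e^{-(1-\epsilon)\lambda(Y)})$, uniformly in $\pi$ for $K$-invariant unit vectors.

The second part of (R2) is due to Kostant [Ko]. The first part is contained in the classification of the unitary dual by Baldoni Silva and Barbasch [BB]. It says that a unitary Langlands quotient $J(\sigma,\nu)$ with $\operatorname{Re}\nu>\rho-\lambda/2$ has $\sigma$ trivial. The reason is that reducibility points satisfy $\langle\nu,\lambda^\vee\rangle\in\mathbb Z$. So a complementary series meeting $(\rho-\lambda/2,\rho)$ persists up to $\nu=\rho$, where the Howe–Moore theorem forces the trivial representation.

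We also use the following consequence of (2.3) and (2.4):
$$f\in\mathcal H^{K_S},\quad \langle d_Tf,f\rangle\ll T^{-1+\epsilon}\text{ for all }\epsilon>0\quad\Longrightarrow\quad f\perp\mathcal E(\mathcal H).\tag{6.1}$$
Indeed, by positivity of $\varphi_z$ for real $z$, spectral mass in $[0,\sigma]$ with $\sigma<\frac12$ would force $\langle d_Tf,f\rangle\gg T^{-2\sigma}$ for large $T$.

**Lemma 6.1.** *Let $G'$ be a product of rank one groups, with $(u_s)$ nontrivial in each factor. Then $\dim\mathcal E(\pi)<\infty$ for every irreducible unitary representation $\pi$ of $G'$.*

*Proof.* Every positive root $\alpha$ has $\alpha(H)\ge1$. Let $V$ be the space of $K$-finite vectors, and let $\bar{\mathfrak n}$ be the sum of the negative root spaces. For $Y\in\mathfrak g_{-\alpha}$ and $f,f'\in V$,
$$\langle d_TYf,f'\rangle=-T^{-\alpha(H)}\langle d_Tf,Yf'\rangle=O(1/T).$$
By (6.1), the projection onto $\mathcal E(\pi)$ vanishes on $V^{K_S}\cap\bar{\mathfrak n}V$. This subspace has finite codimension in $V^{K_S}$, because $\dim V/\bar{\mathfrak n}V<\infty$ (Casselman–Osborne; see [Wa, §3.7]). Since $V^{K_S}$ is dense in $\pi^{K_S}$, the projection has finite rank. ∎

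**Proposition 6.2.** *If $G$ is simple or has property (T), then $\dim\mathcal E(L^2(G/\Gamma))<\infty$.*

*Proof.* Suppose $G$ has property (T). Since $\Gamma$ is irreducible, the orthogonal complement of the constants is a direct integral of tensor products of nontrivial irreducible representations of the simple factors. Apply (R1) with $\mathcal O=\{\lambda\}$, or (R2), to a factor in which the flow is nontrivial. The $K$-finite coefficients of each constituent are then $O(T^{-1+\epsilon})$ along $d_T$. By (6.1), $\mathcal E$ consists of the constants.

Otherwise $G$ is simple of rank one. Spherical complementary series occur in $L^2(G/\Gamma)$ only as finitely many discrete summands (see [La] and [KY, §3.3]). By Lemma 6.1 they contribute a finite-dimensional space to $\mathcal E$. By (R2) and (6.1), the other nontrivial constituents contribute nothing. ∎

### 6.2. Proof of Theorems A and D

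By Proposition 6.2, $G/\Gamma$ satisfies the hypotheses of §4.

On an affine invariant manifold [EM], the action of $S$ is locally free and ergodic. The smooth locus is invariant and of full measure, and the affine measure has a smooth positive density on it. Essential temperedness is the main theorem of Avila and Gouëzel [AG]: for every $\epsilon>0$, the spectrum of the foliated Laplacian in $[0,\frac14-\epsilon]$ consists of finitely many eigenvalues of finite multiplicity.

Theorem A now follows from Corollary 4.5, and statement 1 of Theorem D from Proposition 5.1.

For statement 2, put $\operatorname{inj}(x)=\inf\{\|g-1\|:g\in G\setminus\{1\},\ gx=x\}$, using a faithful representation of $G$. Consider the condition
$$\operatorname{inj}(d_R^{-1}y)\gg R^{-1/2}\qquad(R\ge1).\tag{6.2}$$
It holds for every $y$ if $X$ is compact. In general it holds for almost every $y$, by the Borel–Cantelli lemma along $R=2^k$. This is because $\operatorname{inj}(x)\gg e^{-Cd(x,x_0)}$ and $d(\cdot,x_0)$ has exponential tails. By Proposition 5.2, it remains to show that (6.2) implies (5.2).

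Let $L=R^2$ with $1\le R\le r^{-c}$, where $c>0$ is small. Divide the rectangle $|s|\le L$, $|b|\le1$ into $O(R)$ rectangles with sides at most $cLR^{-1/2}$ and $cR^{-1/2}$. Suppose $p_i=d_{e^{b_i}}u_{s_i}$, for $i=1,2$, come from the same rectangle and satisfy $p_ix=g_iy$ with $g_i=1+O(r)$.

Then $h=g_2^{-1}p_2p_1^{-1}g_1$ fixes $y$. Its conjugate $d_R^{-1}hd_R$ fixes $d_R^{-1}y$ and equals $1+O(cR^{-1/2}+R^Cr)$. By (6.2), $h=1$ when $c$ and $r$ are small. So $|b_1-b_2|+|s_1-s_2|\ll r$.

Each rectangle therefore contributes area $O(r^2)$, and $\omega_{B(y,r)}(L)\ll r^2L^{-1/2}$ for $L\le r^{-2c}$. Together with (4.1), this gives (5.2). ∎

### 6.3. Proof of Theorem B

Now $K$ is the given maximal compact subgroup, with Cartan involution $\vartheta$. It need not contain the image of $K_S$. Write $u_s=\exp(sN)$, and let $H\in\mathfrak a^+$ be conjugate to the neutral element of an $\mathfrak{sl}_2$-triple for $N$. Put $m_n=\mu(B_n)$.

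*Case 1: $N$ is conjugate into the highest root space $\mathfrak g_\lambda$ of a simple factor.* This covers all groups locally isomorphic to $\mathrm{SL}_2(\mathbb R)$.

The minimal parabolic subgroup normalizes $\mathfrak g_\lambda$. By the Iwasawa decomposition, $N$ is therefore $K$-conjugate into $\mathfrak g_\lambda$. Hence $N$ and $\vartheta N$ generate a copy of $\mathfrak{sl}_2$. We obtain a homomorphism $S\to G$ that maps $K_S$ into $K$, and under which the given flow is $(u_{as})$ for some $a>0$. Proposition 6.2 and Theorem 3.1 give (1.1).

*Case 2: $G$ has property (T), and Case 1 does not apply.* We claim that matrix coefficients of mean-zero spherical unit vectors are $O(|n|^{-5/4})$ along $u_n$. The covariances are then $O(\sqrt{m_km_n}\,|k-n|^{-5/4})$ for $k\ne n$. So the variance of $Z_N$ is $O(E_N)$, as in [KY], and Lemma 2.2 applies.

The Cartan projection of $u_n$ is $(\log|n|)H+O(1)$. By (R1) and (R2), the claim holds if $N$ is nonzero in two factors, or in a factor of rank one. So suppose $N$ lies in a single factor, of higher rank.

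A root orthogonal to $\lambda$ is strongly orthogonal to it. Hence (R1) proves the claim unless $\lambda(H)=2$ and $H$ vanishes on all roots orthogonal to $\lambda$. Suppose both conditions hold. Outside type $A$, only one simple root is not orthogonal to $\lambda$. In type $A$ there are two such roots. They are exchanged by the opposition involution, which fixes $H$ because $H$ is conjugate to $-H$. In all types it follows that $H=\lambda^\vee$. The $2$-eigenspace of $\lambda^\vee$ is $\mathfrak g_\lambda$, so we would be in Case 1. This proves the claim.

*Case 3: $G$ is locally isomorphic to $\mathrm{SO}(d+1,1)$ or $\mathrm{SU}(d,1)$ with $d\ge2$.* We use the following facts from [KY, §3.3]. There are finitely many exceptional spherical eigenfunctions $\phi_j$, with parameters $\Delta_j\in(0,\rho)$, and $\phi_j\in L^p$ for $p<2\rho/\Delta_j$. There is a constant $\kappa_G$ with $\kappa_G\rho\ge2$ such that the coefficient of $\phi_j$ along $u_n$ is $O(|n|^{-\kappa_G\Delta_j(1-\epsilon)})$. The coefficients of tempered spherical unit vectors are $O(|n|^{-2+\epsilon})$.

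Choose $p_j>2$ slightly below $2\rho/\Delta_j$. By Hölder's inequality,
$$\|Z_N-E_N\|_2^2\ll E_N+\sum_j\sum_{\substack{k,n\le N\\k\ne n}}(m_km_n)^{1-1/p_j}\,|k-n|^{-\kappa_G\Delta_j(1-\epsilon)}.$$
Since $\kappa_G\rho\ge2$, the $j$-th kernel lies in $\ell^{p_j/2}$ for small $\epsilon$. By Young's inequality the $j$-th double sum is $O(E_N^{2-2/p_j})$. Lemma 2.2 applies. ∎

### 6.4. Proof of Theorem C

Only the divergence case needs proof. It suffices to find $K_S$-invariant sets $\mathcal C(t)\subset\{x:d(x,x_0)>t\}$, of measure $\gg e^{-\varkappa t}$, that satisfy the spectral hypothesis of Theorem 3.1.

Suppose $G$ is simple, or the flow is nontrivial in a factor with property (T). The proof of Proposition 6.2 gives $\dim\mathcal E<\infty$. We can then take $\mathcal C(t)=K_S\cdot\{x:d(x,x_0)>t+C\}$.

Otherwise $G$ is not simple, and the flow is nontrivial only in factors of rank one. Let $G'$ be the product of the factors in which it is nontrivial. By Margulis's theorem $\Gamma$ is arithmetic. Its $\mathbb Q$-rank is positive and at most the real rank of each factor, so it equals one. A minimal $\mathbb Q$-parabolic subgroup $P$ meets each factor of $G'$ in a minimal parabolic subgroup.

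By reduction theory, $X$ is the union of a compact set and finitely many cusps. On each cusp, $d(x,x_0)$ equals a constant multiple of the logarithmic height, up to $O(1)$. Changing the maximal compact subgroup changes this height by $O(1)$, so we may take the height to be $K_S$-invariant. For at least one cusp, the superlevel sets of the height then give sets $\mathcal C(t)$ of the required measure.

The functions $1_{\mathcal C(t)}$ are incomplete Eisenstein series attached to the constant function on the Levi factor of a minimal $\mathbb Q$-parabolic subgroup. By the rank one case of Langlands's theory [La], the representation they generate is contained in the sum of two parts.

- The first part is a direct integral of representations induced from unitary characters of $P$. Their $K$-finite coefficients are bounded by a multiple of the Harish-Chandra function of $G'$, and hence are $O(T^{-1+\epsilon})$ along $d_T$. By (6.1) this part has no exceptional spectrum.
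- The second part is a finite sum of irreducible residual representations. Each has the form $\pi'\otimes\pi''$, where $\pi'$ is an irreducible representation of $G'$ and $S$ acts trivially on $\pi''$. By Lemma 6.1 its spectrum in $[0,\frac12)$ is a finite set.

Multiplicities in the second part may be infinite, which Theorem 3.1 allows. ∎

### 6.5. Proof of Theorem E

Take $G=S$, so that $D=3$. Write $\mathbf x=ge_1$ and $\mathbf y=he_1$, and put $x=g^{-1}\Gamma$ and $y=h^{-1}\Gamma$. The stabilizer of $e_1$ is $(u_s)$. So for small $r$, we have $|\gamma\mathbf x-\mathbf y|\ll r$ if and only if
$$g_1h^{-1}\gamma g=u_s\quad\text{for some }s\in\mathbb R\text{ and some }g_1=1+O(r).$$
In that case $u_sx=g_1y$ and $\|\gamma\|\asymp1+|s|$. Conversely, every relation $u_sx=g_1y$ arises from such a $\gamma$. The constants depend only on $g$ and $h$.

The first assertion now follows from statement 1 of Theorem D. For the lower bound, negative times are covered by (5.1).

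The second assertion follows from statement 2 of Theorem D, again using (5.1) for negative times. The constants do not matter, because convergence of $\int^\infty\psi^2$ is unchanged when $\psi(s)$ is replaced by $c_1\psi(c_2s)$. ∎
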